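\documentclass[a4paper,11pt]{article}
\usepackage{mathtools,amssymb,amsthm,booktabs}
\usepackage[margin=26mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathbb B}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\tr}{tr}
\title{Galois conjugates and the growth of volumes of ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that a lattice in \(\PU(1,n)\) whose Galois conjugates have bounded real rank has covolume at least \(\exp(cn^2\log n)\) for large \(n\).
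This order of growth is optimal, and was known for arithmetic lattices from Prasad's formula.
We allow nonarithmetic lattices, torsion, cusps, and trace fields of any degree.
The result is a case of an inequality, valid for every lattice, between the covolume and the ranks of the conjugates.
We use decay of matrix coefficients to construct a nonzero algebraic integer from short elements of the lattice, and bound its conjugates by a Gram determinant of products of minors.
\end{abstract}

\section{Introduction}

Let \(\Gamma\subset\PU(1,n)\) be a lattice, where \(n\ge2\), and put
\[
 V(\Gamma)=\frac{|\chi_{\mathrm{orb}}(\B^n/\Gamma)|}{n+1}.
\]
The adjoint trace field \(F\) of \(\Gamma\) is a totally real number field.
Each embedding \(\sigma\) of \(F\) carries \(\Gamma\) to a Zariski dense subgroup of \(\PU(r_\sigma,n+1-r_\sigma)\), where \(0\le r_\sigma\le(n+1)/2\).
The identity has \(r_\sigma=1\), and \(\Gamma\) is arithmetic exactly when all other \(r_\sigma\) vanish \cite{BU,BFMS}.
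We put
\[
 \tau(\Gamma)=\frac1{[F:\Q]}\sum_\sigma r_\sigma^2 .
\]
Our main result bounds the volume from below without assuming arithmeticity.

\begin{theorem}\label{main}
There are absolute constants \(c,C,n_0>0\) such that, for \(n\ge n_0\), every lattice \(\Gamma\subset\PU(1,n)\) satisfies
\[
 \log V(\Gamma)\ge\Bigl(\frac{c\log n}{\tau(\Gamma)}-C\Bigr)n^2 .
\]
\end{theorem}

The lattice may be cocompact or not, and neither its torsion nor the field \(F\) is restricted.
For arithmetic lattices, such estimates come from Prasad's formula \cite{Prasad}.
This formula is the last step in the cocompact case of the theorem of Nakano and Matsukawa \cite{NM} on seven points, which leaves nonarithmetic lattices aside.
Emery and Stover \cite{ES} used it to find the least volume of a nonuniform arithmetic quotient, for which \(\log V=\frac12n^2\log n+O(n^2)\) and \(\tau=1\).
Thus the leading term in Theorem~\ref{main} is optimal up to the value of \(c\).
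No volume formula is known for a general lattice.
Hersonsky and Paulin \cite{HP} proved \(V\ge1\) for closed manifolds, and the bound of Adeboye and Wei \cite{AW} for orbifolds tends to zero as \(n\) grows.
Theorem~\ref{main} and Wang's finiteness theorem \cite{Wang} in each dimension give the following statement.

\begin{corollary}\label{cor}
Fix \(r\ge1\), and consider the lattices with \(r_\sigma\le r\) for all \(\sigma\).
For all sufficiently large \(n\), they satisfy
\[
 |\chi_{\mathrm{orb}}(\B^n/\Gamma)|\ge n^{cn^2/(2r^2)} .
\]
In all dimensions \(n\ge2\) together, only finitely many conjugacy classes of them have volume below a given bound.
\end{corollary}

We fall short of proving that the least volume of all lattices tends to infinity.
The theorem forces growth only when \(\tau(\Gamma)\) is below a small multiple of \(\log n\), and we cannot exclude conjugates of larger rank.
It also does not decide whether nonarithmetic lattices exist for \(n\ge4\).
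The constants are effective but far from optimal.

The closest earlier methods that we know are Breuillard's height gap theorem \cite{Breuillard}, the arithmetic Margulis lemma of Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR}, and its application to semi-arithmetic Fuchsian groups of bounded stretch \cite{BCDT}.
They concern a fixed Lie group, whereas our gain comes from the dimension.
We compare an integral determinant with an analytic bound, as in \cite{BP}.
A relation between heights and Gram determinants of integral representations appears in \cite{KK}.

The proof has three parts, with the notation of Section~\ref{prelim}.
Section~\ref{gram} shows that the group \(P_m\) generated by products of \(m\) minors has a very small Gram determinant when \(m\) is a small multiple of \(n\).
Section~\ref{average} shows that certain representations of \(\GL_{n+1}\) have very small average over the elements of \(\Gamma\) in a ball of radius \(O(n+n^{-1}\log V)\).
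In Section~\ref{final}, a Capelli operator removes the other nontrivial representations, so that this ball supplies a nondegenerate integral bilinear form on \(P_m\).
The norm of its determinant is at least one, and this forces the radius to be at least a constant times \(n\log n/\tau\).

\section{Geometry and preliminary estimates}\label{prelim}

Put \(N=n+1\), \(G=\SU(1,n)\subset\SL_N(\C)\), and \(K=G\cap\mathrm U(N)\), and let \(o\in\B^n\) be the point fixed by \(K\).
We replace \(\Gamma\) by its full inverse image in \(G\), and write \(V,\tau\) for the numbers defined above.
From now on \(n\) is sufficiently large, and \(C\) denotes absolute constants that may change from line to line.

We give \(\B^n\) holomorphic sectional curvature \(-4\) and put \(|g|=d(o,go)\).
The singular values of \(g\in G\) are then \(e^{|g|},1,\ldots,1,e^{-|g|}\).
Normalize Haar measure so that \(\{|g|\le R\}\) has measure \(\sinh^{2n}R\).
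The induced measure on \(\B^n\) is the top power of the curvature form of the tautological line bundle, so Gauss--Bonnet gives \(\operatorname{vol}(\Gamma\backslash G)=V/N\).
For \(x\in\SL_N(\C)\) with singular values \(s_i\), we put
\[
 h(x)=\sum_i|\log s_i|=2\max_k\log\|\textstyle\bigwedge^kx\| .
\]
The norm \(\|\cdot\|\) of an operator is its operator norm.
Table~\ref{inputs} lists the main external results; each is stated where it is used.

\begin{table}[htbp]
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Source & Result & Use in this paper\\
\midrule
\cite{BU,BFMS} & Integrality and Hodge theory of the conjugates & Lemma~\ref{height}\\
\cite{Howe,Molev} & Skew duality, extremal projector, Capelli elements & Lemmas~\ref{paths} and~\ref{capelli}\\
\cite{Ottoson,Kraljevic} & Unitary dual of \(\SU(1,n)\) & Lemma~\ref{decay}\\
\cite{CHH} & Uniform bounds for matrix coefficients & Lemma~\ref{decay}\\
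\bottomrule
\end{tabular}
\caption{External results.}\label{inputs}
\end{table}

\begin{lemma}\label{thick}
After a conjugation in \(G\), at most \(e^{CN^2}\) elements \(\gamma\in\Gamma\) satisfy \(|\gamma|\le2\).
In particular, \(V\ge e^{-CN^2}\).
\end{lemma}

Appendix~\ref{appendix} proves this lemma, and we fix such a conjugate throughout.

\begin{lemma}\label{height}
There are a number field \(E\supset F\) and \(a\in\SL_N(\C)\) with \(a\Gamma a^{-1}\subset\SL_N(\mathcal O_E)\).
For every embedding \(\sigma:E\to\C\), there is \(a_\sigma\in\SL_N(\C)\) such that \(\gamma^\sigma=a_\sigma\,\sigma(a\gamma a^{-1})\,a_\sigma^{-1}\) satisfies
\[
 h(\gamma^\sigma)\le8r_\sigma^2|\gamma|\qquad(\gamma\in\Gamma).
\]
Here \(r_\sigma\) is attached to the restriction of \(\sigma\) to \(F\).
\end{lemma}

\begin{proof}
We use two results of \cite[Theorem~1.3.1 and Section~4]{BU}, which rest on \cite{Simpson,EG}; see also \cite{BFMS}.
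First, the adjoint traces of \(\Gamma\) are algebraic integers.
Second, on a torsion-free subgroup of finite index, which we take normal, every Galois conjugate of the standard representation underlies a polarized complex variation of Hodge structure.

The first result makes the ratios of eigenvalues of each \(\gamma\) integral, and hence also its eigenvalues, since \(\det\gamma=1\).
The group is finitely generated and irreducible, so \(E\) and \(a\) exist \cite{Bass}.
On an irreducible local system over a smooth quasi-projective variety, the variation is unique up to a shift of indices \cite[Proposition~1.13]{Deligne}, and the polarization is unique up to a scalar.
The Hodge metric of determinant one over \(\B^n\) is therefore equivariant under all of \(\Gamma\).
Choose \(a_\sigma\) so that this metric is standard at \(o\), and put \(r=r_\sigma\).
If \(r=0\), the representation is unitary and there is nothing to prove.

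On a complex geodesic with disk coordinate \(z\), write the Higgs field as \(A\,dz\), and let \(|\cdot|\) be the Hilbert--Schmidt norm for the Hodge metric.
The polarization has opposite signs on the even and odd Hodge pieces, which \(A\) exchanges.
Hence \(\operatorname{rank}A\le2r\).
By irreducibility the indices of the nonzero pieces are consecutive, so there are at most \(2r+1\) of them.
The centered grading operator \(Q\) thus satisfies \(\|Q\|\le r\) and \([Q,A]=-A\), and
\[
 |A|^2=\bigl|\tr(Q[A,A^*])\bigr|\le r\sqrt{4r}\,\bigl|[A,A^*]\bigr| .
\]
Where \(A\ne0\), the curvature formula for Hodge bundles gives
\[
 \partial_z\partial_{\bar z}\log|A|^2\ge\frac{|[A,A^*]|^2}{|A|^2}\ge\frac{|A|^2}{4r^3}.
\]
Ahlfors's lemma yields \(|A|^2\le8r^3(1-|z|^2)^{-2}\).
On a unit tangent vector, the Higgs field \(\theta\) therefore has trace norm at most \(\sqrt{2r}\sqrt{8r^3}=4r^2\).
The flat connection is the sum of a metric connection and \(\theta+\theta^*\).
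Since \(h\) is subadditive, its value on flat transport grows at a rate at most the trace norm of \(\theta+\theta^*\), which is at most \(8r^2\).
Transport from \(o\) to \(\gamma^{-1}o\) proves the inequality.
\end{proof}

\section{The Gram determinant of products of minors}\label{gram}

Let \(P_m\subset\Z[\GL_N]\) be the additive group generated by the products of \(m\) minors of a matrix, of any sizes, including the empty minor \(1\).
Its rank \(D_m\) is at most \(\binom{2N}N^m\le4^{Nm}\).
These products are the matrix entries of \((\bigwedge\Z^N)^{\otimes m}=\bigwedge(\Z^N\otimes\Z^m)\).
Skew duality \cite[Theorem~4.1.1]{Howe} is the decomposition
\begin{equation}\label{howe}
 \textstyle\bigwedge(\C^a\otimes\C^b)=\bigoplus_\nu\rho_\nu\otimes\rho_{\nu'}
\end{equation}
under \(\GL_a\times\GL_b\).
Here \(\nu\) runs over the partitions with at most \(a\) rows and \(b\) columns, \(\nu'\) is the transposed partition, and \(\rho_\nu\) is irreducible of highest weight \(\nu\).
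Thus \(P_m\otimes\C\) is the direct sum of the spaces of matrix coefficients of the \(\rho_\nu\) with \(m\ge\nu_1\ge\cdots\ge\nu_N\ge0\).

Give \(T_t=(\bigwedge\Z^m)^{\otimes t}\) the inner product for which the monomials are orthonormal.
Let \(H_t(\lambda)\subset T_t\otimes\C\) be the space of highest weight vectors of weight \(\lambda\) for \(\GL_m\).
It is defined over \(\Q\), and we write \(L_t(\lambda)\) for the orthogonal projection of \(T_t\) to it.
Identify \(T_{2N}\) with \((\bigwedge\Z^{2N})^{\otimes m}\).
By \eqref{howe}, \(H=H_{2N}((N^m))\) is the irreducible \(\GL_{2N}\)-module spanned by the \(\omega^{\otimes m}\) with \(\omega\in\bigwedge^N\C^{2N}\) decomposable.

For \(x\in\GL_N(\C)\), let \(\omega(x)\) be the exterior product of the rows of \((1\mid x)\).
Its coordinates are the minors of \(x\) up to sign, and the lines \(\C\omega(x)\) are dense in the Grassmannian.
Pairing with \(\omega(x)^{\otimes m}\) therefore identifies \(H\) with \(P_m\otimes\C\), and \(L_{2N}((N^m))\) with \(P_m\).
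We transfer the norm of \(H\), and denote the Gram determinant of \(P_m\) by \(\Delta_m\).
Since \(\|\omega(x)\|^2=\det(1+xx^*)\), we have
\begin{equation}\label{sup}
 |f(u)|\le2^{Nm/2}\|f\|\qquad(f\in P_m\otimes\C,\ u\in\mathrm U(N)).
\end{equation}

For an array \((\varepsilon^1,\ldots,\varepsilon^{2N})\) with \(\varepsilon^t\in\{0,1\}^m\), put \(\lambda^t=\varepsilon^1+\cdots+\varepsilon^t\) and \(d_{ij}^t=\lambda_i^t-\lambda_j^t+j-i\).
We call the array a path if every \(\lambda^t\) is a partition and \(\lambda^{2N}=(N^m)\).
By Pieri's rule there are exactly \(D_m\) paths.
We call \((t,i,j)\) an approach if \(i<j\) and \((\varepsilon_i^t,\varepsilon_j^t)=(0,1)\).

\begin{lemma}\label{paths}
One has
\[
 -\log\Delta_m\ge\sum_{\text{paths}}\ \sum_{\text{approaches }(t,i,j)}\frac1{d_{ij}^{t-1}} .
\]
\end{lemma}

\begin{proof}
Let \(p\) be the orthogonal projection onto highest weight vectors, and let \(e_\varepsilon\in\bigwedge\Z^m\) be the monomial of weight \(\varepsilon\).
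If \(u\in H_{t-1}(\nu)\) and \(\lambda=\nu+\varepsilon\) is a partition, then
\begin{equation}\label{cg}
 \|p(u\otimes e_\varepsilon)\|^2=\|u\|^2\prod_{\substack{i<j\\(\varepsilon_i,\varepsilon_j)=(0,1)}}\Bigl(1-\frac1{\nu_i-\nu_j+j-i}\Bigr).
\end{equation}
This is the case \(q=1\) of a formula of Elias \cite{Elias}, established by Martin and Spencer \cite[Theorem~5.11]{MS}.
We include a derivation in our normalization.

Let \(X_\alpha,Y_\alpha\) be the raising and lowering operators of a positive root \(\alpha=(i,j)\), and put \(l_\alpha=\lambda_i-\lambda_j+j-i\).
Choose a convex order \(\alpha_1,\alpha_2,\ldots\) of the positive roots.
By the theorem of Asherova, Smirnov and Tolstoy \cite[Section~2]{Molev}, \(p\) acts in weight \(\lambda\) by applying, in this order, the operators
\[
 p_\alpha=\sum_{k\ge0}\frac{(-1)^kY_\alpha^kX_\alpha^k}{k!\,(l_\alpha+1)\cdots(l_\alpha+k)} .
\]
Let \(U_k\) be the span of the nonempty products of \(Y_{\alpha_1},\ldots,Y_{\alpha_k}\) applied to \(u\).
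These operators and the \(X_{\alpha_j}\) with \(j>k\) span a Lie algebra, so \(X_{\alpha_{k+1}}\) preserves \(\C u+U_k\).
It preserves \(U_k\) because \(\alpha_{k+1}\) is not a sum of earlier roots.
Also \(Y_{\alpha_{k+1}}\) maps \(\C u+U_k\) into \(U_{k+1}\).
To compute the coefficient of \(u\otimes e_\varepsilon\), we may therefore let all \(X_\alpha,Y_\alpha\) act on the second factor only.
The resulting multiplier is \(1-(l_\alpha+1)^{-1}\) if \((\varepsilon_i,\varepsilon_j)=(0,1)\), and is \(1\) otherwise.
This proves \eqref{cg}.

By Pieri's rule, \(H_t(\lambda)\) is the orthogonal sum over \(\nu\) of the spaces \(p(H_{t-1}(\nu)\otimes e_{\lambda-\nu})\).
Lift each vector \(u\) of a basis of \(L_{t-1}(\nu)\) to a vector \(\tilde u\in T_{t-1}\) of weight \(\nu\).
The difference \(\tilde u-u\) lies in isotypic components of highest weight greater than \(\nu\).
Hence \(p(\tilde u\otimes e_{\lambda-\nu})\in L_t(\lambda)\) differs from \(p(u\otimes e_{\lambda-\nu})\) only in summands with greater index.
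These vectors generate a subgroup of finite index in \(L_t(\lambda)\).
By triangularity, its Gram determinant is the product of those of the \(L_{t-1}(\nu)\) and of one factor from \eqref{cg} for each basis vector.
Induction on \(t\) and \(-\log(1-x)\ge x\) finish the proof.
\end{proof}

\begin{proposition}\label{small}
There is an absolute constant \(0<\delta<1/100\) such that, for \(m=4\lfloor\delta N/4\rfloor\) and all large \(N\),
\[
 \Delta_m\le N^{-100m^2D_m}.
\]
\end{proposition}

\begin{proof}
Put \(\eta=10^{-6}\).
Weyl's dimension formula for \(H\) gives
\[
 \frac{\log D_m}{Nm}=\frac1{Nm}\sum_{i,j=1}^N\log\Bigl(1+\frac m{i+j-1}\Bigr)\ge\frac1N\sum_{i,j=1}^N\frac1{\delta N+i+j}.
\]
As \(N\to\infty\), the right side tends to \(\int_0^1\!\int_0^1(\delta+x+y)^{-1}\,dx\,dy\), which tends to \(\log4\) as \(\delta\to0\).
We fix \(\delta\le\eta\) such that \(D_m\ge4^{Nm}e^{-\eta^2Nm/8}\) for large \(N\).

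Put \(J=\{m/4+1,\ldots,3m/4\}\), and consider two conditions on an array.
\begin{enumerate}
\item For every \(t\), the mean of \(\lambda_i^t\) over \(i\le m/4\) is at most \(t/2+\eta N\), and its mean over \(i>3m/4\) is at least \(t/2-\eta N\).
\item For every \(1\le k\le m/4\), at least \(Nm/8\) pairs \((t,i)\) with \(i,i+k\in J\) satisfy \(\varepsilon_i^t\ne\varepsilon_{i+k}^t\).
\end{enumerate}
Choose one of the \(4^{Nm}\) arrays uniformly at random.
By Hoeffding's inequality, each of the \(4N\) inequalities in the first condition fails with probability at most \(e^{-\eta^2Nm/4}\).
For fixed \(k\), the events in the second condition are independent, have probability \(1/2\), and number at least \(Nm/2\).
That condition thus fails for \(k\) with probability at most \(e^{-Nm/16}\).
For large \(N\), fewer than \(D_m/2\) arrays violate a condition, so at least half of the paths satisfy both.

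Take such a path.
Since \(\lambda^t\) is a partition, the first condition gives \(|\lambda_i^t-t/2|\le\eta N\) for \(i\in J\).
Telescoping yields, for every \(t\) and \(k\le m/4\),
\[
 \sum_{i,\,i+k\in J}d_{i,i+k}^t\le2\eta Nk+km\le3\eta Nk .
\]
All coordinates start at \(0\) and end at \(N\), so exactly half of the pairs in the second condition give approaches \((t,i,i+k)\).
By Cauchy--Schwarz, the sum of \(1/d_{i,i+k}^{t-1}\) over these approaches is at least
\[
 \frac{(Nm/16)^2}{2N\cdot3\eta Nk}=\frac{m^2}{1536\,\eta k}\ge\frac{600m^2}k .
\]
Summing over \(k\) and applying Lemma~\ref{paths} gives \(-\log\Delta_m\ge300D_mm^2\log(m/4)\).
This exceeds \(100D_mm^2\log N\) for large \(N\).
\end{proof}

We keep this \(\delta\) and this \(m\) for the rest of the paper.

\section{Averages of representations over the lattice}\label{average}

Let \(\mathcal M\) be the set of \(\mu\in\Z^N\) with \(m\ge\mu_1\ge\cdots\ge\mu_N\ge-m\).
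We give each \(\rho_\mu\) a \(\mathrm U(N)\)-invariant norm; then
\begin{equation}\label{sizes}
 \sum_{\mu\in\mathcal M}(\dim\rho_\mu)^2=D_{2m}\le2^{4Nm},\qquad
 \|\rho_\mu(x)\|\le e^{mh(x)}\quad(x\in\SL_N(\C)).
\end{equation}
We call \(\mu\in\mathcal M\) spread if no integer occurs more than \(n-13m\) times among its entries.

We use two facts about unitary representations of \(G\).
Let \(M\subset K\) be the centralizer of a split torus, so that its derived group is \(\SU(n-1)\).
Every irreducible unitary representation that is not tempered is a Langlands quotient \(J(\xi,s)\), with \(\xi\in\widehat M\) and \(0<s\le n\).
Here the trivial representation has \(s=n\), the \(K\)-finite matrix coefficients are \(O(e^{-(n-s)|g|})\), and every \(K\)-type contains \(\xi\).
The first fact is the bound on the length of the complementary series in the classification \cite{Ottoson,Kraljevic}; see also \cite[Section~3]{WZ}.
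\begin{enumerate}
\item[(U1)] If \(J(\xi,s)\) is unitary, then at least \(s-1\) of the \(n-1\) entries of the highest weight of \(\xi|_{\SU(n-1)}\) are equal.
\end{enumerate}
The second is the theorem of Cowling, Haagerup and Howe \cite{CHH}, in which \(\Xi\) is Harish-Chandra's spherical function and \(\ell\) is a positive integer.
\begin{enumerate}
\item[(U2)] Suppose that the matrix coefficients of a dense set of vectors of a unitary representation \(\pi\) lie in \(L^{2\ell+\epsilon}(G)\) for all \(\epsilon>0\).
Then \(K\)-finite unit vectors satisfy
\(|\langle\pi(g)u,v\rangle|\le(\dim\langle Ku\rangle\dim\langle Kv\rangle)^{1/2}\,\Xi(g)^{1/\ell}\).
\end{enumerate}

\begin{lemma}\label{decay}
Let \(\pi\) be any unitary representation of \(G\), let \(\mu\) be spread, and let \(f\) be a matrix entry of \(\rho_\mu\) in an orthonormal basis.
If \(\psi\ge0\) is bounded, compactly supported and bi-\(K\)-invariant, then
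\[
 \|\pi(\psi f)\|\le e^{CN^2}\int_G\psi(g)e^{-m|g|}\,dg .
\]
\end{lemma}

\begin{proof}
The images of \(\pi(\psi f)\) and of its adjoint involve only the \(K\)-types of \(\rho_\mu\oplus\rho_\mu^\vee\).
It is enough to test the operator on unit vectors \(u,v\) involving only these types.
For such vectors, \(\dim\langle Ku\rangle\) and \(\dim\langle Kv\rangle\) are at most \(2(\dim\rho_\mu)^2\le e^{CN^2}\).
By disintegration we may assume that \(\pi\) is irreducible and contains one of these types.

Suppose that \(\pi=J(\xi,s)\).
Apply (U1) and the interlacing rule for \(\SU(n-1)\subset\SU(n)\subset\SU(n+1)\).
It follows that at least \(s-3\) entries of \(\mu\) are equal, so \(n-s\ge13m-3\ge12m\).
Haar measure grows like \(e^{2n|g|}\), and hence (U2) applies with \(\ell=\lceil n/(12m)\rceil\le n/(6m)\).
It applies with the same \(\ell\) when \(\pi\) is tempered.

For \(t=|g|\) and the probability measure on the unit sphere of \(\C^n\), one has
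\[
 \Xi(g)=(\cosh t)^{-n}\int|1-\zeta_1\tanh t|^{-n}\,d\zeta .
\]
The number \(|1-\zeta_1\tanh t|\) is at least \(e^{-2t}\) and at least \(y/2\), where \(y=1-|\zeta_1|^2\) has density \((n-1)y^{n-2}\) on \([0,1]\).
The integrand is thus at most \(e^{nt/2}(2/y)^{3n/4}\), and \(\Xi(g)\le C^ne^{-nt/2}\).
We obtain \(|\langle\pi(g)u,v\rangle|\le e^{CN^2}e^{-3m|g|}\).
Since \(|f(g)|\le e^{2m|g|}\) by \eqref{sizes}, integration proves the lemma.
\end{proof}

The next estimate needs no spectral gap for functions on \(\B^n/\Gamma\).

\begin{proposition}\label{mixing}
For every \(R>0\), there is a probability measure \(w\) on \(\{\gamma\in\Gamma:|\gamma|\le2R+2\}\) such that, for every spread \(\mu\),
\[
 \Bigl\|\sum_\gamma w(\gamma)\rho_\mu(\gamma)\Bigr\|\le e^{CN^2}Ve^{-mR/2}.
\]
\end{proposition}

\begin{proof}
Let \(\pi\) be the right regular representation on \(L^2(\Gamma\backslash G)\).
For a function \(\alpha\) on \(G\), put \(\alpha^\Gamma(g)=\sum_\gamma\alpha(\gamma g)\) and \(\check\alpha(g)=\alpha(g^{-1})\).
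For bounded functions of compact support, unfolding gives
\begin{equation}\label{unfold}
 \sum_{\gamma\in\Gamma}(\alpha*\psi*\beta)(\gamma)=\int_{\Gamma\backslash G}\alpha^\Gamma\cdot\pi(\psi)\check\beta^\Gamma .
\end{equation}
Let \(\chi,\phi\) be the characteristic functions of \(\{|g|\le1\}\) and \(\{|g|\le R\}\).
Put \(b_1=\int\chi\ge1\), \(b=\int\phi\), and \(w_0=\chi*\phi*\phi*\chi\).
The operator \(\pi(\phi)\) is self-adjoint, so \eqref{unfold} and Cauchy--Schwarz give
\[
 W:=\sum_\gamma w_0(\gamma)=\|\pi(\phi)\chi^\Gamma\|^2\ge b^2b_1^2/V .
\]
By Lemma~\ref{thick}, \(\chi^\Gamma\le e^{CN^2}\), and hence \(\|\chi^\Gamma\|^2\le e^{CN^2}b_1\).

Since \(\rho_\mu\) is a homomorphism,
\[
 w_0\rho_\mu=(\chi\rho_\mu)*\bigl((\phi*\phi)\rho_\mu\bigr)*(\chi\rho_\mu).
\]
Each entry of \(\sum_\gamma w_0(\gamma)\rho_\mu(\gamma)\) is therefore a sum of \((\dim\rho_\mu)^2\) expressions \eqref{unfold}, in which \(|\alpha|,|\check\beta|\le e^{2m}\chi\).
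Lemma~\ref{decay} and \eqref{sizes} yield
\[
 \Bigl\|\sum_\gamma w_0(\gamma)\rho_\mu(\gamma)\Bigr\|\le e^{CN^2}b_1\int_G(\phi*\phi)(g)e^{-m|g|}\,dg .
\]
Split the integral at \(|g|=R/2\).
As \(\phi*\phi\le b\) and \(\int\phi*\phi=b^2\), it is at most \(b\sinh^{2n}(R/2)+b^2e^{-mR/2}\le2b^2e^{-mR/2}\).
The measure \(w=w_0/W\) has the required properties.
\end{proof}

\section{An integral determinant and the volume}\label{final}

\subsection{The remaining representations}

The space \(\det^{-m}P_{2m}\otimes\C\) is the direct sum of the spaces of matrix coefficients of the \(\rho_\mu\) with \(\mu\in\mathcal M\).

\begin{lemma}\label{capelli}
There is an endomorphism \(\mathcal D\) of the group \(\det^{-m}P_{2m}\) that acts on the matrix coefficients of each \(\rho_\mu\) by an integer \(\kappa(\mu)\), such that
\[
 \kappa(0)\ne0,\qquad|\kappa(\mu)|\le(2N)^{56m^2}\le e^{CN^2}|\kappa(0)| .
\]
Moreover, \(\kappa(\mu)=0\) unless \(\mu\) is zero or spread.
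\end{lemma}

\begin{proof}
For \(\mu\in\mathcal M\), put \(\nu=\mu+(m^N)\) and \(y_j=\nu'_j+2m-j\) for \(1\le j\le2m\).
These are distinct integers in \([0,N+2m-1]\), and they determine \(\mu\).
For \(b\in\Z\), the Capelli element of \(\mathfrak{gl}_{2m}\) is the column determinant of \((E_{ij}+(2m-i-b)\delta_{ij})\), where the \(E_{ij}\) are the standard generators.
It is central and acts on \(\rho_{\nu'}\) by \(\prod_j(y_j-b)\) \cite[Section~2]{Molev}.
It preserves \(\bigwedge(\Z^N\otimes\Z^{2m})\) and commutes with \(\GL_N\).
By \eqref{howe}, multiplication by these scalars therefore preserves the group \(P_{2m}\) of integral matrix coefficients.
We take the product over \(b\) in
\[
 I=\{m,\ldots,15m-1\}\cup\{N-13m,\ldots,N+m-1\},
\]
so that \(\kappa(\mu)=\prod_{b\in I}\prod_j(y_j-b)\).
There are \(56m^2\) factors, each of absolute value at most \(2N\).

For \(\mu=0\), the \(y_j\) are the \(2m\) integers of \([0,N+2m-1]\) outside \([m,N+m-1]\).
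Thus \(|\kappa(0)|\ge((14m)!)^{4m}\ge m^{56m^2}\), which proves the inequalities.
If \(\mu\ne0\) and \(\kappa(\mu)\ne0\), some \(y_j\) lies in \([15m,N-13m-1]\).
Then \(k=\nu'_j\) satisfies \(13m<k<N-13m\) and \(\mu_k>\mu_{k+1}\).
No entry of \(\mu\) occurs more than \(\max(k,N-k)\le n-13m\) times.
\end{proof}

Each minor of \(x^{-1}\) is, up to sign, a minor of \(x\) divided by \(\det x\).
For \(f,g\in P_m\), the function \(f\check g:x\mapsto f(x)g(x^{-1})\) therefore lies in \(\det^{-m}P_{2m}\).
For \(x\in\SL_N(\C)\), we define a bilinear form on \(P_m\otimes\C\) by
\[
 B_x(f,g)=\bigl(\mathcal D(f\check g)\bigr)(x).
\]
Fourier inversion on \(\mathrm U(N)\), with its probability measure, gives
\begin{equation}\label{fourier}
 B_x(f,g)=\sum_{\mu\in\mathcal M}\kappa(\mu)\dim\rho_\mu\,\tr\bigl(A_\mu\rho_\mu(x)\bigr),\qquad
 A_\mu=\int_{\mathrm U(N)}(f\check g)(u)\rho_\mu(u)^{-1}\,du .
\end{equation}
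In particular, \eqref{sup} and \eqref{sizes} imply
\begin{equation}\label{form}
 |B_x(f,g)|\le2^{5Nm}(2N)^{56m^2}e^{mh(x)}\|f\|\,\|g\| .
\end{equation}

\begin{proposition}\label{nondeg}
There is an absolute constant \(C_1\) with the following property.
The number \(R=2(\log V+C_1N^2)/m\) is positive, and some linear combination of the forms \(B_\gamma\) with \(\gamma\in\Gamma\) and \(|\gamma|\le2R+2\) is nondegenerate.
\end{proposition}

\begin{proof}
Lemma~\ref{thick} gives \(R>0\) for large \(C_1\).
Take \(w\) from Proposition~\ref{mixing}, and put \(B=\sum_\gamma w(\gamma)B_\gamma\).
Let \(f\in P_m\otimes\C\) be nonzero, and scale it so that \(\int_{\mathrm U(N)}|f|^2=1\).
The function \(g(x)=\overline{f(x^*)}\) belongs to \(P_m\otimes\C\), and \(f\check g=|f|^2\) on \(\mathrm U(N)\).
In \eqref{fourier} we then have \(A_0=1\) and \(\|A_\mu\|\le1\).
Lemma~\ref{capelli}, Proposition~\ref{mixing} and \eqref{sizes} give
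\[
 \Bigl|\frac{B(f,g)}{\kappa(0)}-1\Bigr|\le e^{CN^2}Ve^{-mR/2}=e^{(C-C_1)N^2}.
\]
For \(C_1>C\), this shows that \(B(f,g)\ne0\).
\end{proof}

\subsection{A comparison at all embeddings}

\begin{proposition}\label{product}
Let \(S\subset\Gamma\) be finite, and suppose that some linear combination of the \(B_\gamma\) with \(\gamma\in S\) is nondegenerate.
In the notation of Lemma~\ref{height}, put \(h_\sigma=\max_{\gamma\in S}h(\gamma^\sigma)\).
Then
\[
 \frac1{[E:\Q]}\sum_\sigma h_\sigma\ge m\log N .
\]
\end{proposition}

\begin{proof}
We may remove elements without changing the span of the \(B_\gamma\) until \(|S|\le D_m^2\).
In a basis of \(P_m\), the determinant of \(\sum_\gamma c_\gamma B_\gamma\) is a nonzero polynomial of degree \(D_m\) in the \(c_\gamma\).
It therefore takes a value \(\beta\ne0\) at some integers \(0\le c_\gamma\le D_m\).

For \(a\in\SL_N(\C)\), put \(f^a(x)=f(axa^{-1})\).
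The operator \(\mathcal D\) commutes with conjugation, so \(B_{axa^{-1}}(f,g)=B_x(f^a,g^a)\).
The map \(f\mapsto f^a\) has determinant one on \(P_m\otimes\C\), because \(\SL_N\) has no nontrivial character.
Hence \(\beta\) is unchanged by a simultaneous conjugation of the elements of \(S\).
Conjugating them into \(\SL_N(\mathcal O_E)\) shows that \(\beta\in\mathcal O_E\).
The same invariance shows that \(\sigma(\beta)\) is the determinant of \(\sum_\gamma c_\gamma B_{\gamma^\sigma}\).

The absolute value of this determinant is at most \(\Delta_m\) times the \(D_m\)th power of the norm of the form.
Since \(\sum c_\gamma\le D_m^3\le2^{6Nm}\), Proposition~\ref{small} and \eqref{form} give
\[
 \frac{\log|\sigma(\beta)|}{D_m}\le-100m^2\log N+56m^2\log(2N)+11Nm\log2+mh_\sigma .
\]
As \(m\ge\delta N/2\), the right side is at most \(m(h_\sigma-m\log N)\) for large \(N\).
The sum of the left sides over \(\sigma\) is nonnegative, since \(\beta\) is a nonzero algebraic integer.
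\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take \(R\) from Proposition~\ref{nondeg}, and put \(S=\{\gamma\in\Gamma:|\gamma|\le2R+2\}\).
Every embedding of \(F\) has the same number of extensions to \(E\).
Proposition~\ref{product} and Lemma~\ref{height} thus give \(m\log N\le16\tau(R+1)\), and
\[
 \log V=\frac{mR}2-C_1N^2\ge\frac{m^2\log N}{32\tau}-\frac m2-C_1N^2 .
\]
This is the assertion with \(c=\delta^2/128\).
\end{proof}

\appendix
\section{A conjugate with few short elements}\label{appendix}

We follow the idea of Kazhdan and Margulis \cite{KM}, using the operator norm to make the Zassenhaus neighborhood independent of \(n\).

\begin{proof}[Proof of Lemma~\ref{thick}]
For \(x=go\), put \(q_\gamma(x)=\|g^{-1}\gamma g-1\|\).
By the three lines theorem, \(q_\gamma\) is convex along geodesics.
Choose \(x\) so that the finite set \(S(x)=\{\gamma\in\Gamma:q_\gamma(x)<1/10\}\) has the least possible size.
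Suppose that it contains a nonscalar element \(\gamma_0\).

Let \(\gamma\in\Gamma\) satisfy \(q_\gamma(y),q_{\gamma_0}(y)\le1/10\) at some point \(y\).
If \(q_a(y),q_b(y)\le1/10\), then \(q_{[a,b]}(y)\le q_b(y)/4\).
Discreteness therefore makes \(\langle\gamma,\gamma_0\rangle\) nilpotent.
On an irreducible subquotient of \(\C^N\) of dimension greater than one, a noncentral element of the second center of the image would conjugate some generator to a different scalar multiple of itself.
That generator would have trace zero there, although its eigenvalues are within \(1/10\) of \(1\).
Hence the group is triangularizable, and its commutators are unipotent.

Put \(b_0=\gamma\) and \(b_{k+1}=\gamma_0b_k\gamma_0^{-1}b_k^{-1}\), so that \(b_k=1\) for large \(k\).
Suppose that \(\gamma_0\) is semisimple, \(k\ge1\), and \(b_{k+1}=1\).
Then the unipotent element \(b_k\) commutes with \(\gamma_0\), and \(\gamma_0^{-1}b_k\) is conjugate to \(\gamma_0^{-1}\); thus \(b_k=1\).
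By descending induction, \(\gamma\) commutes with \(\gamma_0\).
Suppose instead that \(\gamma_0\) is parabolic, with unique fixed point \(z\in\partial\B^n\).
If \(b_{k+1}\) fixes \(z\), then so does \(b_k\gamma_0b_k^{-1}\), and hence so does \(b_k\).
In this case \(\gamma\) fixes \(z\).

We now choose a ray from \(x\) on which \(q_\gamma\) is nondecreasing for all these \(\gamma\).
In the parabolic case, take the ray pointing away from \(z\).
The convex function \(q_\gamma\) is bounded in the direction of \(z\), so it is nondecreasing on this ray.
In the semisimple case, let \(Z\subset\C^N\) be the eigenspace containing negative vectors if \(\gamma_0\) is elliptic, and the sum of the two isotropic eigenlines if it is loxodromic.
Take a geodesic through \(x\) perpendicular to the ball of \(Z\), and the ray pointing away from this ball.
The involution that is \(1\) on \(Z\) and \(-1\) on \(Z^\perp\) commutes with \(\gamma\) and reverses the geodesic.
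Thus \(q_\gamma\) is convex and symmetric about the foot of the geodesic, and is again nondecreasing on the ray.

In both cases \(\gamma_0\) does not fix the endpoint of the ray, so \(q_{\gamma_0}\) is unbounded on it.
At a point \(y\) of the ray with \(q_{\gamma_0}(y)=1/10\), we obtain \(S(y)\subset S(x)\setminus\{\gamma_0\}\), a contradiction.
Hence \(S(x)\) consists of scalars, and we conjugate so that \(x=o\).

An element with \(|\gamma|\le2\) satisfies \(\|\gamma^{\pm1}\|\le e^2\).
Two such elements at distance less than \(e^{-2}/10\) in operator norm differ by one of the \(N\) scalars in \(G\).
Comparing volumes of balls in the real vector space of matrices bounds their number by \(N(1+20e^4)^{2N^2}\).
This number also bounds the fibers of the map from \(\{|g|\le1\}\) to \(\Gamma\backslash G\), which gives \(V\ge e^{-CN^2}\).
\end{proof}

\end{document}
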